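\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\ve}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fM}{\mathfrak{M}}
\allowdisplaybreaks

\title[Weyl products and a problem of Erd\H{o}s and Szekeres]{On the maximum of Weyl products and a problem of Erd\H{o}s and Szekeres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for arbitrary positive integers $a_1,\dots,a_n$ the maximum over $x$ of $\prod_{k=1}^n|2\sin(\pi a_kx)|$ is at least $\exp((\log n)^{5/2-o(1)})$. By a construction of Belov and Konyagin, the exponent $5/2$ cannot be replaced by a number larger than $4$. We also show that a cosine polynomial with $n$ non-zero integer coefficients and no constant term has minimum at most $-(\log n)^{3/2-o(1)}$.
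\end{abstract}

\maketitle

\section{Introduction and statement of the results}

Let $a_1,\dots,a_n$ be positive integers, not necessarily distinct. In the terminology of Aistleitner, Larcher, Pillichshammer, Saad Eddin and Tichy \cite{ALPST},
$$
\prod_{k=1}^n|2\sin(\pi a_kx)|=\prod_{k=1}^n|1-e^{2\pi ia_kx}|
$$
is the \emph{Weyl product} of the points $\{a_kx\}$. They bound such products in terms of the discrepancy of the points, and they study the Kronecker case $a_k=k$ for fixed $x$. In 1959 Erd\H{o}s and Szekeres \cite{ES} asked how small the product can be made for all $x$ at once, that is, they asked for the growth of
$$
f(n)=\inf_{a_1,\dots,a_n}\ \max_{x}\ \prod_{k=1}^n|2\sin(\pi a_kx)|.
$$

Erd\H{o}s and Szekeres showed that $\log f(n)=o(n)$. This was improved by Atkinson \cite{At}, Odlyzko \cite{Od}, Kolountzakis \cite{Kol}, and finally by Belov and Konyagin \cite{BK}, who proved
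\begin{equation}\label{BK}
\log f(n)\ll(\log n)^4.
\end{equation}
Erd\H{o}s expected $f(n)$ to grow faster than every power of $n$. However, the original lower bound $\sqrt{2n}$ was improved only in 2025, to $2\sqrt n$, by Tang \cite{Ta}. For results under restrictions on the $a_k$ see Bourgain and Chang \cite{BC} and the references in \cite{Ta}. Our main result confirms Erd\H{o}s's expectation with a bound of the same shape as \eqref{BK}.

\begin{theorem}\label{th1}
For every $\ve>0$ and all sufficiently large $n$ we have
$$
f(n)\ge\exp\big((\log n)^{5/2-\ve}\big).
$$
\end{theorem}

The bound \eqref{BK} comes from a cosine polynomial with positive integer coefficients of sum $n$ whose minimum is $-O((\log n)^3)$. In the other direction, the solution of Littlewood's conjecture \cite{Kon,MPS} shows that the minimum is at most $-c\log n$. If all coefficients equal $1$ this is Chowla's cosine problem, where a power of $n$ is now known \cite{Be,JMTZ}. For coefficients of arbitrary size we gain a power over the Littlewood bound.

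\begin{theorem}\label{th2}
Let $\ve>0$ and let $n$ be sufficiently large. For distinct positive integers $a_1,\dots,a_n$ and non-zero integers $c_1,\dots,c_n$ we have
$$
\min_x\sum_{k=1}^nc_k\cos(2\pi a_kx)\le-(\log n)^{3/2-\ve}.
$$
\end{theorem}

We do not close the gaps between $5/2$ and $4$, and between $3/2$ and $3$.

The proof of Theorem \ref{th1} has three parts. The logarithm of the product is a sum of dilates of one cosine polynomial, and we first show that these dilates account for a factor $(\log n)^{1-o(1)}$. We then prove an inverse theorem, by which the coefficient sequence of a counterexample is essentially a signed sum of $n^{o(1)}$ arithmetic progressions. Finally we show that positivity forces many more progressions than the inverse theorem allows.

The second part is closest to earlier work. For $L^1$ norm $O(\log n)$ the inverse Littlewood problem was studied by Bloom and Green \cite{BG} and solved by Alsalem \cite{Al}. A version for integer-valued functions is given in \cite{SL}, where, as below, one argues at the first point at which an error reaches a threshold. We need a result for norms as large as $(\log n)^{3/2-\ve}$. The use of outer functions goes back to \cite{MPS}. Lemma \ref{capture} is a variant of Bloom's theorem on large spectra \cite{Bl}, the colouring in Lemma \ref{cutoff} uses ball growing as in \cite{AP}, and the growth of entropy over many scales in the last part is in the spirit of Hochman \cite{Ho}.

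Section \ref{s2} contains notation and auxiliary results. The dilates are treated in Section \ref{s3} and the inverse theorem in Section \ref{s4}. In Section \ref{s5} we deduce Theorems \ref{th1} and \ref{th2}.

\section{Notation and auxiliary results}\label{s2}

Fix $0<\ve<1/10$, put $\delta=\ve/10^4$ and $T=\log n$, and let $n$ be large. Exponents in $T^{O(1)}$ are absolute; other implied constants may depend on $\ve$. We write $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to $\Z$. For $u:\Z\to\mathbb{C}$ let
$$
\hat u(x)=\sum_au(a)e(-ax),\qquad\|u\|_A=\int_0^1|\hat u|,\qquad\Delta_bu(a)=u(a)-u(a-b),
$$
and let $\|u\|_{(a)}$ be the $\ell^2$ norm of $u$ on $(-\infty,a]$. Standard facts from additive combinatorics are taken from \cite{TV}.

We assume that one of the theorems fails, so that we are in one of two cases.
\begin{itemize}
\item[(P)] Here $L=T^{5/2-\ve}$ and $m(a)=\#\{k:a_k=|a|\}$, and
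$$
F(x):=-2\sum_k\log|2\sin(\pi a_kx)|=\sum_{t\ge1}\frac{\hat m(tx)}t\ge-2L.
$$
\item[(C)] Here $L=T^{3/2-\ve}$, $m(\pm a_k)=c_k$, $m=0$ elsewhere, and $\hat m\ge-2L$.
\end{itemize}
Put $N=\max a_k$.

\begin{lemma}\label{reduce}
We have $\|m\|_A\le T^4$, $n\le\|m\|_1\le nT^2$ and $N\ge n/T^4$. After replacing $L$ by $L+1$ we may assume that $\log N\le T^{13}$.
\end{lemma}

\begin{proof}
A function of mean zero which is at least $-2L$ has $L^1$ norm at most $4L$. In case (P) the function $\sum_{d\le n^3}\mu(d)F(dx)/d$ differs from $\hat m$ by $O(1)$ in $L^2$, so $\|m\|_A\ll LT$. The first assertions follow, since $|m|\le\|m\|_A$.

Take a maximal dissociated subset of $\{a_k\}$, of size $D$. H\"older's inequality with exponent $T$ and Rudin's inequality give $D\ll\|m\|_A\sqrt{TD}$, so $D\ll T^9$ (an argument of Zygmund and Pichorides, see \cite{BG}). Each $a_k$ is a combination of these elements with coefficients $0,\pm1$. Suppose that $\log N>T^{13}$, and take a prime $Q\in(2N,4N]$. By Dirichlet's theorem there is $0<u<Q$ such that all $a_k'=Q\|ua_k/Q\|$ are at most $2DQ^{1-1/D}\le N^{1-T^{-10}}$. They are positive, and distinct $a_k$ remain distinct. At the points $j/Q$ the new product or cosine polynomial takes values of the old one. By Bernstein's inequality $L$ therefore increases by $O(n^2N^{-T^{-10}})$. We repeat this step as long as possible. The losses add up to $o(1)$.
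\end{proof}

We use the parameters
\begin{gather*}
\Lambda=e^{(\log T)^3},\qquad W=\lceil e^{T^{4\delta}}\rceil,\qquad\kappa=W^{30},\qquad k=\kappa^{10},\qquad R=k^{10},\\
P=e^{T^{40\delta}},\qquad X=e^{T^{1-40\delta}},\qquad K=T^{3/2-\ve/2}.
\end{gather*}
A \emph{level} is a power $H$ of $R^3$ in $[nX^{-1/4},nX^{-1/5}]$. There are $\gg T^{1-44\delta}$ levels.

A bounded function $G(x)=\sum_{b\ge0}G_be(-bx)$ is called \emph{causal}, and $Gu$ is the function with transform $G\hat u$. The values of $Gu$ on $(-\infty,a]$ depend only on those of $u$ there, so $\|Gu\|_{(a)}\le\|G\|_\infty\|u\|_{(a)}$. Given $\Sigma\subset\R/\Z$, the \emph{outer function of $\Sigma$} is the causal $g$ with $|g|=N^{-10}$ on $\Sigma$, $|g|=1$ elsewhere, and mean $N^{-10|\Sigma|}$. It satisfies
\begin{equation}\label{outer}
\|1-g\|_2^2\le T^{O(1)}|\Sigma|.
\end{equation}

\begin{lemma}\label{gap}
Let $U\ge2$ and $Y\subset[-N,0]$. Suppose that $\|v\|_A\le U$, $\|v\|_2^2\le U|Y|$, and $|v|\ge1/U$ on $Y$. Then there are $\lambda\ll(\log U)^7$ and a proper progression $\cP=\{\sum n_iq_i:|n_i|\le N_i\}\subset[-2N,2N]$ of rank at most $\lambda$, with $|\log(|\cP|/|Y|)|\le\lambda$, such that a translate of $\cP$ contains $e^{-\lambda}|Y|$ points of $Y$.
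\end{lemma}

\begin{proof}
Pair $v$ with its phase on $Y$ and use $\|\hat v\|_{4/3}^2\le\|\hat v\|_1\|\hat v\|_2$. This shows that $Y$ has additive energy at least $U^{-7}|Y|^3$. The Balog--Szemer\'edi--Gowers theorem gives $Y'\subset Y$ of size $U^{-O(1)}|Y|$ and doubling $U^{O(1)}$. By Sanders \cite[Theorem 1.1]{Sa}, the set $2Y'-2Y'$ contains a proper symmetric progression of rank $O(\log^6U)$ and size at least $e^{-O(\log^7U)}|Y'|$. Pl\"unnecke's inequality and Ruzsa's covering lemma finish the proof.
\end{proof}

Given a level $H$, we call a function $w\ge0$ with $\int w\le T^4$ \emph{diffuse} if every $v$ with $|\hat v|\le w$ satisfies $|v|\le10^{-3}$ at all but $H/k$ points of $[-N,0]$. To a progression $\cP$ we attach the probability measure $\pi$ on $\Z^d$ proportional to $\exp(-\sum|n_i|/N_i)$. We also write $\pi$ for its image on $\Z$; note that $\hat\pi>0$. If $w\le RH$ is not diffuse, we apply Lemma \ref{gap} with $U=R^2$, and then translate and rotate $v$. With $\lambda=T^{29\delta}$ we obtain $v$ and a progression $\cP$ of rank at most $\lambda$ such that
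\begin{equation}\label{nondiff}
|\hat v|\le w,\qquad|\cP|\ge e^{-\lambda}H,\qquad\pi\{\operatorname{Re}v\ge10^{-4}\}\ge e^{-\lambda}.
\end{equation}

\section{Proof of the estimates for the dilates}\label{s3}

An \emph{atom} is a function $e(\gamma a)u(a)$ together with a set $B\subset[-2N,2N]$, where $|B|\ge n/\sqrt X$, $u$ is supported in $[-N^2,N^2]$, and $\|u\|_1\le N^5$. Its \emph{variation} is the mean of $\|\Delta_{b-b'}u\|_1$ over $b,b'\in B$. We say that $m$ is \emph{$S$-tame up to $a$} if on $(-\infty,a]$ it equals a sum of at most $P^{1/100}$ atoms whose variations add up to at most $S$. The next proposition says that, as far as $m$ is tame, it behaves like a function of norm $K$.

\begin{proposition}\label{major}
There are $w\ge0$ with $\int w\le K$, and a diffuse $w_H$ for each level $H$, with the following properties.
\begin{itemize}
\item[a)] If $m$ is $H\Lambda^{-4/5}$-tame up to $a<0$, then $m=v+r$, where $\|r\|_{(a)}^2\le H/\sqrt\Lambda$ and
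$$
|\hat v|\le w+w_H+|\hat m|1_{\{|\hat m|>RH\}}+w',\qquad\int w'\le10^{-4}.
$$
\item[b)] If $m$ is $TH$-tame up to $-1$, then $|m|$ has mean $O(K)$ on every arithmetic progression of difference at most $N^2$ and length at least $nX^{-1/6}$.
\end{itemize}
\end{proposition}

In case (C) we can take $w=|\hat m|$, so for the rest of this section we are in case (P). Call an integer \emph{rough} if all its prime factors exceed $P$, and put
$$
F^\sharp(x)=\sum_{t\le n^3\text{ rough}}\frac{\hat m(tx)}t.
$$
M\"obius inversion over the primes up to $P$ gives $\|F^\sharp\|_1\ll L\log P$.

Let $\cS^*$ be the set of rough squarefree $s\le X$ with at most $10\log T$ prime factors. A non-zero integer of size $e^{T^{O(1)}}$ has at most $\Lambda^{1/10}$ divisors in $\cS^*$. For $1\le q\le N^2$ put
$$
\fM_s(q)=\{z:\|qz-j/s\|\le X^{-200}\text{ for some $j$ coprime to $s$}\}.
$$
A closed set $Z\subset\R/\Z$ is \emph{thin} if its $i$-fold sumset has measure at most $X/n$ for all $i\le T$. We call $s\in\cS^*\setminus\{1\}$ \emph{bad} for $(Z,q)$ if $(s,q)>1$ or $|Z\cap\fM_s(q)|>1/(nX^{10})$.

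\begin{lemma}\label{denom}
If $Z$ is thin, then the sum of $1/s$ over the bad $s$ is at most $P^{-1/11}$.
\end{lemma}

\begin{proof}
Those with $(s,q)>1$ contribute $T^{O(1)}/P$. It suffices to show that an interval $[Y,2Y]$ with $P\le Y\le X$ contains fewer than $Y^{0.9}$ of the others. Suppose not. For each of them choose a reduced fraction $j/s$ which accounts for measure at least $1/(nX^{11})$ of $Z$. Let $A_i$ be the set of $i$-fold sums of these fractions modulo one, where $i\le T$.

For $\xi\in A_i$, all but $2\Lambda Y^{0.8}$ of our $s$ have greatest common divisor at most $Y^{0.2}$ with the denominator of $\xi$. Such an $s$ shares a divisor of size at least $Y^{0.8}$ with the denominator of $\xi+j/s$. So each element of $A_{i+1}$ arises from at most $2\Lambda Y^{0.2}$ such pairs $(\xi,s)$, and $|A_{i+1}|\ge\sqrt Y|A_i|$. For the first $i$ with $Y^{i/2}\ge X^{13}$ all denominators are at most $X^{28}$. The $i$-fold sumset of $Z$ then contains $X^{13}$ disjoint sets of measure $1/(nX^{11})$, a contradiction.
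\end{proof}

Given at most $P^{1/40}$ pairs $(Z,q)$ with $Z$ thin, their \emph{admissible set} $\cS$ consists of those $s\in\cS^*$ which have no divisor that is bad for one of the pairs. The reciprocals of all rough squarefree $s\le X$ have sum $\gg\log X/\log P$, and those with more than $10\log T$ prime factors contribute $O(T^22^{-10\log T})$. So by Lemma \ref{denom}
$$
\cL:=\sum_{s\in\cS}\frac{\varphi(s)}{s^2}\gg T^{1-80\delta}.
$$
Let $q$ occur in one of the pairs, let $c_s$ be Ramanujan's sum, and put $J=\lceil X^{500}\rceil$. Define
$$
D_su(a)=\frac1J\sum_{0\le i<sJ}c_s(i)u(sa-qi),\qquad\Phi_s(y)=\frac1{sJ}\sum_{0\le i<sJ}c_s(i)e(-iy).
$$
Since $(s,q)=1$ and $|c_s(i)|\le(s,i)$, we have
\begin{equation}\label{Ds}
\widehat{D_su}(x)=\sum_{sz=x}\Phi_s(qz)\hat u(z),\qquad\|D_su\|_1\le\sum_a(s,a)|u(a)|.
\end{equation}
The function $\Phi_s$ is a sum of normalized Dirichlet kernels centred at the reduced fractions $j/s$. Hence $\sum_s|\Phi_s|\ll1$, and $|\Phi_s(qz)|\le X^{-299}$ for $z\notin\fM_s(q)$. Put
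$$
\cD_q=\sum_{s\in\cS,\ s>1}\frac{\gamma_s}sD_s,\qquad\gamma_s=\frac1\cL\sum_{t:\,ts\in\cS}\frac{\varphi(t)}{t^2}\le1.
$$
Then $\|\cD_qu\|_A\ll\|u\|_A$. For $a<0$ the values of $\cD_qu$ on $(-\infty,a]$ depend only on those of $u$ there.

\begin{lemma}\label{ident}
On the set $\{x:\|qx\|\le X^{-1000}\}$ we have
$$
\hat m(x)+\widehat{\cD_qm}(x)=\frac1\cL\sum_{s\in\cS}\frac1s\sum_{sz=x,\ z\in\fM_s(q)}F^\sharp(z)
$$
up to an error of $L^1$ norm $T^{O(1)}/P$.
\end{lemma}

\begin{proof}
As $z$ runs through the solutions of $sz=x$, the point $qz$ runs through the multiples of $1/s$, up to an error $X^{-1000}$. So $\Phi_s(qz)=1_{\fM_s(q)}(z)+O(X^{-400})$, and $\varphi(s)$ of the solutions lie in $\fM_s(q)$. Insert the definition of $F^\sharp$. The terms $t=s$ give $\hat m(x)$. If $s=ts'$ with $s'>1$, then $z\mapsto tz$ maps the points belonging to $s$ onto those belonging to $s'$, and is $\varphi(t)$-to-one. These terms give $\widehat{\cD_qm}(x)$, with a negligible error.

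The remaining terms have $L^1$ norm at most $\|m\|_A\sum_{t>1}p_t/t$, where $p_t$ is the largest proportion of a coset of $t^{-1}\Z/\Z$ that lies in $\bigcup_{t\nmid s}\fM_s(q)$. The rough $t$ with $(t,q)>1$ contribute $T^{O(1)}/P$, so let $(t,q)=1$. If $t>X^3$ then $p_t\ll1/X$. If $t\le X^3$, the centres of the arcs which meet the coset have the form $\xi+j/t$ with $\xi$ fixed. Such a fraction has denominator divisible by $t$ unless $j$ lies in one particular class modulo some prime factor of $t$. Hence $p_t\ll T/P$.
\end{proof}

\begin{lemma}\label{dust}
Let $m$ be $S$-tame up to $a<0$, where $n/X\le S\le n$. There are at most $P^{1/100}$ thin sets with the following property. Let $q_j$ be at most $P^{1/100}$ integers in $[1,N^2]$, and suppose that the pairs defining $\cS$ include each of these sets with each $q_j$. Let $G_j$ be causal with $\sum|G_j|\le2$, and put $\psi=\sum G_j\cD_{q_j}m$. If $\|\psi\|_A\le T^{O(1)}$, then $\|\psi\|_{(a)}^2\le\Lambda^{1/4}S$.
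\end{lemma}

\begin{proof}
For each atom let $\beta$ be the law of $b-b'$, and replace $u$ by its convolution with $\lceil T^{20}\rceil$ copies of $\beta$. On $(-\infty,a]$ this gives $m=u_0+u_1$. Here $u_1$ is the sum of the smoothed atoms, $u_0$ is supported in $[-2N^2,a]$, and $\|u_0\|_1\le T^{O(1)}S$. Define $\psi_0,\psi_1$ like $\psi$, with $u_0,u_1$ in place of $m$. By \eqref{Ds} we have $|\hat\psi_0|\le T^{O(1)}\Lambda^{1/10}S$.

The function $(1-\hat\beta)^{1/2}$ is subadditive, and $|\{\hat\beta\ge1/2\}|\le2\sqrt X/n$. So the sets $\gamma+\{\hat\beta\ge1-T^{-3}\}$ are thin. These are our sets, and outside them $|\hat u_1|\le1$. Moreover $|\hat u|>nX^{30}$ implies $1-\hat\beta\le X^{-30}$. By Kneser's inequality for $X^{14}$-fold sums, this happens on a set of measure at most $1/(nX^{13})$.

Let $\Sigma$ be the set of all $sz$ with $s\in\cS\setminus\{1\}$, where either $|\hat u_1(z)|>nX^{31}$, or $z$ lies both in one of our thin sets and in some $\fM_s(q_j)$. Then $|\Sigma|\le1/(nX^7)$, and outside $\Sigma$ formula \eqref{Ds} gives $|\hat\psi_1|\le n/X$. If $g$ is the outer function of $\Sigma$, then $|g\hat\psi_1|\le n/X$ everywhere.

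Now $g\psi$ vanishes to the left of $-N$ and equals $g\psi_0+g\psi_1$ on $[-N,a]$. Restriction to this interval multiplies the $A$-norm by $O(\log N)$. By Parseval's identity,
$$
\|g\psi\|_{(a)}^2\le\|1_{[-N,a]}\,g\psi\|_A\,\|g(\hat\psi_0+\hat\psi_1)\|_\infty\le T^{O(1)}\Lambda^{1/10}S.
$$
Finally $|\hat\psi|\le nX^2$, so $\|\psi-g\psi\|_2^2\le n/X$ by \eqref{outer}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{major}]
Fix a level $H$, and start with $|\hat m|$ restricted to the set where $H/R\le|\hat m|\le RH$. If this is not diffuse, take $v$ and $\pi$ from \eqref{nondiff}. Since
$$
e^{-\lambda}\ll\sum_a\pi(a)|v(a)|^2\le\iint|\hat v(x)\hat v(\gamma)|\hat\pi(x-\gamma)\,dx\,d\gamma,
$$
some set $\Omega_j=\{x:\hat\pi(x-\gamma)\ge e^{-2\lambda}\}$ carries mass at least $e^{-2\lambda}$. Remove it and repeat. After at most $e^{3\lambda}$ steps a diffuse function $w_H$ remains.

For each $j$ let $A_j$ be the transform of $e(\gamma a)\pi(a)(1+\operatorname{sgn}a)$. It is causal, with real part $\hat\pi(x-\gamma)>0$. So $A_j^{1/2}$ is causal with argument in $[-\pi/4,\pi/4]$. Put
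$$
G_j=\frac{e^{2\lambda}A_j^{1/2}}{1+e^{2\lambda}\sum_lA_l^{1/2}},\qquad G_0=1-\sum_jG_j,\qquad Z_j=\{|A_j|\ge1/P\}.
$$
The $G_j$ are causal, $\sum_{j\ge1}|G_j|\le\sqrt2$, and $|G_j|\le P^{-1/3}$ outside $Z_j$. Also $|G_0|\le1$, and $|G_0|\le2e^{-\lambda}$ on each $\Omega_j$.

If $q_i$ is a generator of $\cP$, then $\|\Delta_{q_i}(\pi(1+\operatorname{sgn}))\|_1\ll1/N_i$. Hence $\|q_i(x-\gamma)\|\ll P/N_i$ on $Z_j$. Parseval's identity for the subprogression with sides $\lfloor N_i/P^2\rfloor$ shows that $Z_j$ is thin. The longest side of $\cP$ exceeds every fixed power of $X$. By Dirichlet's theorem, some multiple $q^{(j)}\in[1,N^2]$ of its generator therefore satisfies $\|q^{(j)}x\|\le X^{-1000}$ on $Z_j$.

Now let $j,l$ run through the indices of all levels, and let $\cS_0$ be the admissible set of the pairs $(Z_l,q^{(j)})$. For $s\in\cS_0$ let $U_s$ be the union over $j$ of the sets $\{z\in\fM_s(q^{(j)}):sz\in Z_j\}$. With a large constant $C$ put
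$$
w(x)=\frac C{T^{1-80\delta}}\sum_{s\in\cS_0}\frac1s\sum_{sz=x,\ z\in U_s}|F^\sharp(z)|.
$$
If $z\in U_s\cap U_{s'}$ and $s\nmid s'$, then $s'z\in Z_l\cap\fM_{s/(s,s')}(q^{(j)})$ for some $j,l$. Thus $|U_s\cap U_{s'}|\le P/(nX^{10})$ for $s\ne s'$. Since $|F^\sharp|\le nT^4$, we get $\int w\ll T^{80\delta-1}(\|F^\sharp\|_1+1)=o(K)$.

For a), add the pairs required by Lemma \ref{dust} to obtain $\cS\subset\cS_0$. Put $\psi=\sum G_j\cD_{q^{(j)}}m$, summed over the indices of level $H$. By Lemma \ref{ident},
$$
|\hat m+\hat\psi|\le w+|G_0\hat m|+w'',\qquad\int w''=o(1).
$$
In particular $\|\psi\|_A\le T^{O(1)}$, so Lemma \ref{dust} bounds $\|\psi\|_{(a)}$. We put $-\psi$ into $r$, together with the part of $G_0m$ on which $|\hat m|<H/R$. The part of $G_0\hat m$ on $\bigcup\Omega_j$ goes into $w'$.

For b), let $q$ be the difference, let $\cS$ be as required by Lemma \ref{dust}, and let $G$ be the average over the shifts $qi$ with $0\le i<X^{1001}$. Then $|G|\le1/X$ where $\|qx\|>X^{-1000}$. As the sets $\fM_s(q)$ are disjoint, Lemma \ref{ident} gives $\|Gm+G\cD_qm\|_A\ll K$. Lemma \ref{dust} gives $\|G\cD_qm\|_{(-1)}^2\le nX^{-1/6}$. This proves b) for progressions of negative integers. The general case follows, because $m$ is even and non-negative.
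\end{proof}

\section{Proof of the inverse theorem}\label{s4}

\begin{proposition}\label{inverse}
The function $m$ is $TH$-tame up to $-1$ for some level $H$. Moreover $m=\sum_iu_i+y$ with $\|y\|_1\le nX^{-1/6}$, where the $u_i$ are $O(\sqrt T)$ finitely supported integer-valued functions such that
$$
\|\Delta_{q_i}u_i\|_1\le V_i,\qquad1\le q_i\le4N,\qquad V_i\ge1,\qquad\sum_i\log V_i\ll T^{1-\ve/2}.
$$
\end{proposition}

By the pigeonhole principle we can fix a level $H$ such that the restriction $w_0$ of $w$ to $\{H/R\le w\le RH\}$ has integral at most $h:=T^{1/2-\ve/3}$. We need three lemmas.

\begin{lemma}\label{capture}
There are sets $B_1,\dots,B_I\subset[-2N,2N]$, with $1\le I\ll h$, such that:
\begin{itemize}
\item[(i)] $|B_i|\ge He^{-E_i}$, where $E_i\ge1$ and $\sum E_i\le T^{1-\ve/2}$;
\item[(ii)] $|(B_i+a)\cap B_j|\le|B_i||B_j|/(RH)$ for all $a$ and all $i\ne j$;
\item[(iii)] the restriction of $w_0$ to the complement of $\bigcup\Gamma_i$ is diffuse, where $\Gamma_i=\{x:\|bx\|\le1/R\text{ for all }b\in B_i-B_i\}$.
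\end{itemize}
\end{lemma}

\begin{proof}
Start with $B_1=[1,H]$. If (iii) fails, take $v,\pi$ from \eqref{nondiff} for the restricted weight. Put $c=10^{-4}$ and $h'=\|v\|_A\le h$. Choose $x_1,x_2,\dots$ independently with density $|\hat v|/h'$, and put $\phi_t(a)=\operatorname{Re}(e(ax_t)\hat v(x_t)/|\hat v(x_t)|)$. Let $Z_t$ be the mass of the measure $\prod_{l\le t}(1+\phi_l/2)\,\pi$, and $\pi_t$ its normalization. Then
$$
\E Z_t\ge e^{-\lambda}\Big(1+\frac c{2h'}\Big)^t,\qquad Z_{t+1}\le Z_t\Big(1+\frac{|\hat\pi_t(x_{t+1})|}2\Big).
$$
So for some $t\ll h\lambda$ and some outcome we have $\int|\hat\pi_t\hat v|\ge c/2$. The set $\{|\hat\pi_t|\ge c/(4h)\}$ then carries mass at least $c/4$ of the restricted weight.

Partition $\cP$ according to the values of $n_i/N_i$ and of $ax_l$ modulo one $(l\le t)$, with precision $R^{-2}$. Let $B$ be the largest class, so that $|B|\ge H\exp(-O(h\lambda\log R))$. For $b\in B-B$, the corresponding shift changes the density of $\pi_t$ on $\Z^d$ by a factor $1+O(TR^{-2})$. Hence $|1-e(bx)||\hat\pi_t(x)|\ll TR^{-2}$, and adding $B$ to our list removes mass $c/4$. After $O(h)$ steps (iii) holds.

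If (ii) fails, replace $B_i$ and $B_j$ by $(B_i+a)\cap B_j$, which has at least $He^{-E_i-E_j}/R$ elements. This preserves (iii). In the end $\sum E_i\ll h^2\lambda\log R$.
\end{proof}

We identify a probability measure on the positive integers with the corresponding causal function.

\begin{lemma}\label{smooth}
Let $\alpha$ be such a measure, and $\chi=l^{-1}\sum_{l\le t<2l}\alpha^t$. Let $u$ be integer-valued, with $\|\Delta_bu\|_{(a)}^2\le S$ whenever $b$ is a sum of at most $2l$ points of the support of $\alpha$. Then for some $\vartheta\in[1/3,2/3]$ the function $u'=\lfloor\chi u+\vartheta\rfloor$ satisfies
$$
\|u'-u\|_{(a)}^2\ll S,\qquad\E_{b\sim\alpha}\|\Delta_bu'\|_{(a)}^2\ll S/\sqrt l.
$$
\end{lemma}

\begin{proof}
Put $U=\chi u$. Clearly $\|U-u\|_{(a)}^2\le S$, which gives the first bound. For independent steps $b_0,\dots,b_t$, the conditional expectations of $u(j-b_0-\dots-b_t)$ given one step are independent and identically distributed. By Bessel's inequality each has at most $1/(t+1)$ times the full variance. Also $(1-\alpha)U=(\alpha^l-\alpha^{2l})u/l$. Summing over $j\le a$, we get $\E_b\|\Delta_bU\|_{(a)}^2\ll S/l$.

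Choose $\vartheta$ at random. If $|\Delta_bU(j)|\ge1/6$ then $\Delta_bu'(j)\ll|\Delta_bU(j)|$. Otherwise $|\Delta_bu'(j)|\le1$. In that case it is non-zero with probability at most $3|\Delta_bU(j)|$, and only if $|U(j)-u(j)|\ge1/6$, which holds for $O(S)$ values of $j$. Now use the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{cutoff}
Let $v$ be supported in $[-N,0]$, with $\|v\|_A\le T^{O(1)}$ and $\|v\|_2^2\le T^{O(1)}H$. Put $Y=\{|v|\ge1/10\}$. There is a function $\theta=\sum_j\theta_j\phi_j$, with $T^{O(1)}$ terms, such that
$$
\sum_Y|1-\theta|^2\ll H/\Lambda^2,\qquad\|\theta\|_A\le W.
$$
The $\phi_j$ are transforms of measures of norm at most $W$. The $\theta_j$ take values in $[0,1]$, satisfy $\sum\|\theta_j\|_1\le WH$, and are atoms with $\gamma=0$ and variation at most $H/W^{10}$.
\end{lemma}

\begin{proof}
In this proof let $\lambda=(\log T)^{22}$. Apply Lemma \ref{gap} repeatedly with $U=\Lambda^3$. We cover all but $H/\Lambda^2$ points of $Y$ by disjoint sets $Y_i$ with $|Y_i|\ge e^{-\lambda}H$. Each lies in a translate of a progression $\cP_i$ of rank at most $\lambda$ with $|\log(|\cP_i|/H)|\le\lambda$. For $i\ne j$ put $d(i,j)=\lambda+\log(|\cP_i+\cP_j|/H)$. This is a pseudometric by Ruzsa's triangle inequality, and
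\begin{equation}\label{far}
|(\cP_i+a)\cap\cP_j|\le\frac{|2\cP_i||2\cP_j|}{|\cP_i+\cP_j|}\le He^{O(\lambda)-d(i,j)}.
\end{equation}

Take a maximal $T^{2\delta}$-separated net of indices. We claim that it has $T^{O(1)}$ elements. Let $y_i$ be the phase of $v$ on $Y_i$, divided by $|Y_i|$. The set $\{|\hat y_i|\ge1/(20\|v\|_A)\}$ carries mass $1/20$ of $|\hat v|$. By \eqref{far} and Parseval's identity for $y_i*y_j$, two of these sets meet in measure at most $e^{O(\lambda)-d(i,j)}/H$. By the Cauchy--Schwarz inequality the intersections carry total mass $o(1)$, and the claim follows.

Below, balls are counted in the net. To each net point we assign a radius $r=100^lT^{2\delta}$, with $l=O(1)$, such that its ball of radius $100r$ is at most $T^\delta$ times as large as its ball of radius $r$. For each $r$ choose a maximal $3r$-separated set of \emph{centres} among the points with this radius. In any family of these centres, the one with the smallest $r$-ball has at most $T^\delta$ others within distance $90r$. So we can colour all centres with $O(T^\delta)$ colours in such a way that centres of equal colour have equal radius $r$ and are $90r$ apart.

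Assign each index $i$ to a centre $j$ within distance $4r$, where $r$ is the radius of $j$. Let $C_j$ be the union of the $Y_i$ assigned to $j$, and put $\theta_j=1_{C_j+\cP_j}*1_{\cP_j}/|\cP_j|$. Then $\theta_j=1$ on $C_j$. By Ruzsa's covering lemma its support is covered by $e^{5r}$ translates of $\cP_j$, and $\|\theta_j\|_A\le e^{5r}$. It is an atom as required, with $B$ the subprogression with sides $\lfloor N_i/W^{13}\rfloor$. Put
$$
\theta=1-\prod_{\text{colours}}\Big(1-\sum_{j\text{ of this colour}}\theta_j\Big).
$$
Telescoping gives the stated form, with norms $\exp(O(T^{3\delta}))$. We have $\theta=1$ on $\bigcup C_j$, except where two supports of the same colour meet. By \eqref{far} there are at most $He^{-T^{2\delta}}$ such points, and $|\theta|\le T^{O(T^\delta)}$ everywhere.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inverse}]
Let $\alpha_i$ be the law of $|b-b'|$ for distinct random $b,b'\in B_i$. Let $\mathcal B_i$ be the set of sums of at most $2k$ points of its support, and put $\chi_i=\kappa^{-1}\sum_{\kappa\le t<2\kappa}\alpha_i^t$. The masses of $\alpha_i$ are at most $4/|B_i|$. By Lemma \ref{capture}(ii), for $i\ne j$ the sum and the difference of independent samples from $\alpha_i$ and $\alpha_j$ have masses at most $16/(RH)$.

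Let $\Sigma$ be the set where $w>RH$, or $|\hat m|>RH$, or $|\hat\alpha_i|\ge1/2$ for two indices $i$. Then $|\Sigma|\le T^{O(1)}/(RH)$. Let $g$ be its outer function. Outside $\Sigma$, all but at most one of the $|\hat\chi_i|$ are below $2^{-\kappa}$.

We prove by induction on $a\le-1$ that there are integer-valued $m_i$, supported in $[-N,a]$, with
\begin{equation}\label{state}
m=\sum_im_i\ \text{ on }(-\infty,a],\qquad\|\Delta_bm_i\|_{(a)}^2\le H\quad(b\in\mathcal B_i).
\end{equation}
This is trivial for $a<-N$. Assume it for $a-1$. In Steps 1 to 4, identities are meant on $(-\infty,a]$.

\emph{Step 1: smoothing.} Apply Lemma \ref{smooth} to $m_i$ with $l=k$, and call the result $u_i$. Extend it to $a$ by letting $u_i(a)$ be the nearest integer to $\alpha_iu_i(a)$. Then
\begin{equation}\label{ui}
\|\Delta_bu_i\|_{(a)}^2\ll H\quad(b\in\mathcal B_i),\qquad\E_{b\sim\alpha_i}\|\Delta_bu_i\|_{(a)}^2\ll H/\kappa^5.
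\end{equation}
Only the new point has to be checked. For the first bound use $\Delta_bu_i(a)=\alpha_i\Delta_bu_i(a)-(1-\alpha_i)u_i(a-b)+O(1)$. For the second, bound the variance of $u_i(a-b)$ by comparing $u_i(a-b)$ and $u_i(a-b')$ with $u_i(a-b-b')$.

Since $u_i=\sum_{t\le N}\alpha_i^t(1-\alpha_i)u_i$, we have $\|u_i\|_{(a)}\le N^2$. The function $1+N^{-2}-\hat\alpha_i$ has a causal inverse. Dividing by it, we see that for causal $G$
\begin{equation}\label{divide}
|G|\ll\kappa|1-\hat\alpha_i|+N^{-2}\quad\Longrightarrow\quad\|Gu_i\|_{(a)}^2\ll H/\kappa^3.
\end{equation}

\emph{Step 2: the error.} Put $y=m-\sum u_i$ on $(-\infty,a]$, and $y=0$ elsewhere. Then $\|y\|_{(a-1)}\ll I\sqrt H$. The function $G=g(1-\sum\hat\chi_i)$ is bounded by $3$ and satisfies the hypothesis of \eqref{divide} for every $i$. So $\|Gy-Gm\|_{(a)}^2\ll I^2H/\kappa^3$. As $|Gm|\le3T^4$ and $\|1-G\|_2\le1/2$, we get $|y(a)|\le\sqrt H+\|y\|_2/2$. Thus $\|y\|_1\le\|y\|_2^2\ll I^2H$. By \eqref{outer} we can now remove $g$ from $Gy$, and obtain
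\begin{equation}\label{yeq}
y-\sum_i\chi_iy=Gm+r_1,\qquad\|r_1\|_{(a)}^2\le H/\kappa^2.
\end{equation}
At each point select an index $i$ for which $|\chi_iy|$ is largest, and let $\rho$ be the sum of the other $|\chi_jy|$. Then
\begin{equation}\label{rho}
\|\rho\|_2^2\le\sum_{i\ne j}\langle\chi_i|y|,\chi_j|y|\rangle\ll\frac{I^2\|y\|_1^2}{RH}\le H/\kappa^2.
\end{equation}

\emph{Step 3: $m$ is $H\Lambda^{-4/5}$-tame up to $a$.} By \eqref{yeq}, Lemma \ref{cutoff} applies to $v=1_{[-N,a]}Gm$ and gives $Y$ and $\theta$. Lemma \ref{smooth}, applied to $y$ with $l=\kappa$, gives roundings $y_i$ of $\chi_iy$. With $y^*=y-\sum y_i$ we have
$$
m=\sum_i(u_i+y_i)+\theta v+\sum_i\theta\cdot(\chi_iy-y_i)+\theta r_1+(1-\theta)y^*.
$$
Outside $Y$, the function $y^*$ vanishes unless $|r_1|+\rho\ge1/10$, so $|y^*|\ll I(|r_1|+\rho)^2$ there. On $Y$, and for $\theta r_1$, we use the Cauchy--Schwarz inequality. The last two terms thus have $\ell^1$ norm at most $T^{O(1)}H/\Lambda$, and they form one atom.

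Cutting a function off at $a$ at most doubles the $\ell^1$ norm of $\Delta_b$ on $(-\infty,a]$, since the last value in each class modulo $b$ is the sum of the preceding differences. So the integer-valued functions $u_i$ and $y_i$, cut off at $a$, have variation at most $H/W^{10}$ with respect to $B_i$. The same holds for $\chi_iy$, by the entropy argument of \cite{KV}. Indeed, the mutual information between one step and a sum of $t+1$ steps is the increment of entropy from $\alpha_i^t$ to $\alpha_i^{t+1}$. For $t<2\kappa$ these increments add up to $T^{O(1)}$, so Pinsker's inequality gives $\E_b\|\Delta_b\chi_i\|_1\le T^{O(1)}/\sqrt\kappa$.

The remaining terms are therefore $T^{O(1)}$ products $\phi u$. In each, $\phi$ is the transform of a measure of norm at most $W^2$, and $u$ has variation at most $H/W^{10}$ and $\|u\|_1\le WH$. Replacing the measure by a random sample of $W^{10}$ point masses changes $\phi u$ by at most $H/W^2$ in $\ell^1$ on average. This gives the required atoms.

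\emph{Step 4: absorbing the error.} Call a function \emph{negligible} if on $(-\infty,a]$ its modulus is at most $1/100+|r|$, with $\|r\|_{(a)}^2=o(H)$. Let $G'$ be causal with $|G'|\le3$, and with $|G'|\le R^{-1/2}$ on $\Sigma\cup\bigcup\Gamma_i$. Then $G'm$ is negligible. This follows from Step 3, Proposition \ref{major}a) and Lemma \ref{capture}(iii), because the part of $w$ below $H/R$ contributes only to $r$. It applies to $G'=G$, and to $G'=g\chi_i\Delta_b$ for $b\in\mathcal B_i$.

Let $y_i'$ equal $y$ where the index $i$ was selected, and $0$ elsewhere. By \eqref{yeq} and \eqref{rho}, $y_i'-\chi_iy$ is negligible. Define the new $m_i$ as $u_i+y_i'$. For $b\in\mathcal B_i$ we have
\begin{align*}
\Delta_bm_i={}&\Delta_b(y_i'-\chi_iy)+g\chi_i\Delta_bm+\Delta_b(1-\chi_i)u_i\\
&-\sum_{j\ne i}g\chi_i\Delta_bu_j+(1-g)\chi_i\Delta_b(u_i+y).
\end{align*}
The third and fourth terms have squared norm $o(H)$ by \eqref{divide}. So has the last, by \eqref{outer}, since $\Delta_b(u_i+y)$ has $\ell^1$ norm $O(I^2H)$ on $(-\infty,a]$. Hence $|\Delta_bm_i|\le3/100+|r|$ with $\|r\|_{(a)}^2=o(H)$. As $\Delta_bm_i$ is integer-valued, $|\Delta_bm_i|\le2|r|$. This proves \eqref{state}.

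\emph{Step 5: each part is one-dimensional.} Take $a=-1$ and $u=m_i$. Put $D(t)=\{b:\|\Delta_bu\|_1\le t\}$. As in Step 3 we have $B_i-B_i\subset D(2H)$, which gives the first assertion of the proposition. If $\|u\|_1\le He^{CE_i}$, with $C$ a large constant, we put $u$ into the error term. Suppose not.

For $b\in D(\|u\|_1)$ we have $\sum_j\min(|u(j)|,|u(j-b)|)\ge\|u\|_1/2$. Summing over $b$ gives $|D(\|u\|_1)|\le2\|u\|_1$. Since $D(t)+D(t')\subset D(t+t')$, it follows that $|D(t)|\le4t+1$ for $t\le\|u\|_1$. Hence the $2^j$-fold sumset of $B_i-B_i$ has at most $2^{j+4}H$ elements for $j\le20E_i$. One of these sumsets $A$ must satisfy $|A+A|<2.5|A|$. By Freiman's $3k-4$ theorem it lies in an arithmetic progression of length at most $1.5|A|+1$, with difference $q_i\le4N$. So $jq_i\in A-A$ for $0\le j\le l:=\lfloor|A|/4\rfloor$.

Let $U$ be the average of $u$ over the shifts $jq_i$, $0\le j<l$. Then $\|U-u\|_1\le He^{O(E_i)}$ and $\|\Delta_{q_i}U\|_1=\|\Delta_{lq_i}u\|_1/l\le e^{O(E_i)}$. Both bounds hold in the mean for $\lfloor U+\vartheta\rfloor$, with $\vartheta$ uniform in $[0,1)$. This gives the decomposition on the negative integers, and $m$ is even.
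\end{proof}

\section{Proofs of Theorems \ref{th1} and \ref{th2}}\label{s5}

Put $V=\exp(T^{1-\ve/3})$, $K'=T^{3/2-\ve/3}$ and $\eta=\exp(-T^\delta)$. We first pass to step functions on $\R$.

\begin{lemma}\label{model}
There are a finite family $\cM$ of integer-valued step functions, supported in some interval $[-\Theta,\Theta]$, and a positive measure $\nu$ on $\R$ of mass at most $K'$, such that:
\begin{itemize}
\item[(i)] each $M\in\cM$ has at most $V$ jumps and $|M|\le K'$, and one of them is a non-zero constant on an interval of length $X^{1/10}$;
\item[(ii)] $M(u)\approx\int g_M(y)e(uy)\,d\nu(y)$ for each $M\in\cM$, with $|g_M|\le1$;
\item[(iii)] $\check\nu(u):=\int e(uy)\,d\nu(y)\approx\sum_j\gamma_jM_j(u/t_j)$, where $M_j\in\cM$, $1\le t_j\le P$, $\gamma_j\ge0$, and $\Gamma:=\sum\gamma_j$ satisfies $1\le\Gamma\ll T^{80\delta}$.
\end{itemize}
Here $\approx$ means that on $[-P^3\Theta,P^3\Theta]$ the two sides differ by at most $\eta$, outside a set of measure $1$.
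\end{lemma}

\begin{proof}
Use Proposition \ref{inverse}. The set where $|\hat m|\ge n/T^5$ contributes at least $n/2$ to $\int|\hat m|^2$. At each of its points some $|\hat u_i|$ exceeds $n/T^6$, so that $\|q_ix\|\le X^{o(1)}/n$. We may assume that $i=1$ accounts for at least $n/T$ of the integral.

Start with $q=q_1$. As long as some $q_i\nmid q$ has $q_i/(q_i,q)\le V_i^2P$, replace $q$ by their least common multiple. In the end $q=q_1X^{o(1)}$. Put $M=\sum_{q_i\mid q}u_i$ and $M_r(u)=M(r+q\lfloor u\rfloor)$ for $0\le r<q$. Each $M_r$ has total variation at most $V$. Every other $u_i$ is bounded by $V_i$ and is supported on at most $V_i$ classes modulo $q_i$. So $|m-M|$ has mean $O(T/P)$ on progressions of difference $q$ and length at least $\ell_0/P$, where $\ell_0=nX^{-1/7}$.

The average of $m$ over $\lceil nX^{-1/100}\rceil$ consecutive multiples of $q$ has squared $\ell^2$ norm $\gg n/T$, and $\ell^1$ norm at most $nT^2$. So its modulus is $\gg T^{-3}$ somewhere. Hence some $M_r$ is a non-zero constant on an interval of length $nX^{-1/50}$.

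Let $\tau_\ell(u)=\ell^{-1}\max(1-|u|/\ell,0)$. For $\ell_0/P\le\ell\le\ell_0$, and $u$ at distance at least $2\ell_0$ from the jumps of $M_r$, we have
\begin{equation}\label{line}
\sum_im(r+qi)\tau_\ell(u-i)=M_r(u)+O(T/P).
\end{equation}
By Proposition \ref{major}b) the left side is always $O(K)$. So we may truncate the values of $M_r$ at $\pm K'$. We may also assume that $M_r$ vanishes outside $[-2N,2N]$.

In case (C) let $F_1=F_2=\hat m+2L$. In case (P) let
$$
F_1(x)=\sum_d\frac{\mu(d)}d(F(dx)+2L),\qquad F_2(x)=\sum_d\frac1d(F(dx)+2L),
$$
where $d$ divides the product of the primes up to $P$. In both cases $|F_1|\le F_2$. For $0<|a|\le N^4$, the Fourier coefficients of $F_1$ and $F_2$ at $a$ are
$$
m(a)+O(\eta^2)\qquad\text{and}\qquad\sum_{t\mid a,\ t\le P}\gamma_t'\,m(a/t)+O(\eta^2),
$$
where $\gamma_1'=1$ and $0\le\gamma_t'\le d(t)/t$, with $d(t)$ the number of divisors. Indeed, with $\sigma=1/\log T$,
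$$
\sum_{t\mid a,\ t>P}\frac{d(t)}t\le P^{-\sigma}\prod_{p\mid a}(1-p^{\sigma-1})^{-2}\le P^{-\sigma}(\log T)^{O(1)}.
$$
Form the sum in \eqref{line} with $\ell=\ell_0$ and $r=0$ for the coefficients of $F_2$. It is the transform of a positive measure $\nu$ of mass $O(K\log^2P)$. For the coefficients of $F_1$ and any $r$, it is the transform of a measure dominated by $\nu$. This gives (ii).

For (iii), split the term with index $t$ into classes of $i$ modulo $t$. It becomes a sum of $(t,q)$ terms, each $\gamma_t'/t$ times a sum \eqref{line} with $\ell=\ell_0/t$ at a point $u/t+O(1)$. The exceptional sets have measure $O(P^3V\ell_0)$. Finally we take $nX^{-1/8}$ as the unit of length.
\end{proof}

We will show that no such family exists. All test functions used below are supported in $[-P^3\Theta,P^3\Theta]$.

The \emph{impurity} of an interval, for a given $M$, is the proportion of it on which $M$ differs from its most frequent value. By continuity we have:
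\begin{itemize}
\item[$(*)$] if all subintervals of length $\ell$ of an interval $J$ have impurity below $\beta'\le1/10$, then they have the same most frequent value, and $J$ has impurity below $\beta'+\ell/|J|$.
\end{itemize}
Put $\beta=T^{-10}$ and
$$
\Omega_\ell(u)=2\tau_{\ell/2}(u)-\tau_{\ell/2}(u-\ell)-\tau_{\ell/2}(u+\ell).
$$
This kernel is even and has integral zero. Its transform is non-negative and $\ll\min((\ell y)^2,(\ell y)^{-2})$.

\begin{lemma}\label{descent}
Suppose that an interval of length $\ell$ has impurity at least $2\beta$ for $M\in\cM$. Put $\ell_s=T^{-20}P^{-s}\ell$. Then the interval contains a point $a$ such that $|M*\Omega_{\ell_s}(a+\ell_s)|\ge2/5$ for all but $\log_2V$ integers $s\ge0$.
\end{lemma}

\begin{proof}
We construct nested intervals $J_s$ of length $P^{-s}\ell$ and impurity at least $\beta_s$, where $\beta_0=2\beta$. Their common point is $a$. Put $\beta'=\beta_s-\beta/T$. Suppose that $J_s$ has two disjoint subintervals of length $|J_s|/P$ and impurity at least $\beta'$. Then let $J_{s+1}$ be the one with fewer jumps, and $\beta_{s+1}=\beta'$. This happens at most $\log_2V$ times, so always $\beta_s\ge\beta$.

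Otherwise all such subintervals lie in one interval of length $3|J_s|/P$. Apply $(*)$ on its two sides, and let $y_\pm$ be the most frequent values there. If they were equal, or if one side were shorter than $\beta|J_s|/(2T)$, then $J_s$ would have impurity below $\beta_s$. So by $(*)$ we can choose $J_{s+1}$ with impurity at least $1/10$, and keep $\beta_{s+1}=\beta_s$. For such $s$ we have $M*\Omega_{\ell_s}(a+\ell_s)=(y_+-y_-)/2+O(K'\beta)$.
\end{proof}

Put $D=\lceil T^\delta\rceil$ and $G=X^{1/(100D)}$. Positivity produces a tree of jumps with $D$ widely separated scales.

\begin{lemma}\label{tree}
For each $i\le D$ there are $M\in\cM$, a set $\cA$ of at least $T^{\ve i/3}$ sequences $(s_1,\dots,s_i)$ of integers in $[0,T]$, and numbers $c$ and $d_1,\dots,d_i>0$, as follows. To each sequence belongs a point $c+\xi_1+\dots+\xi_i$, which lies in an interval of length $\ell\ge X^{1/10}G^{-3i}$ and impurity at least $2\beta$. Here $\ell=d_i/G$ if $i\ge1$. The number $\xi_l$ depends only on $s_1,\dots,s_l$, and it changes by more than $d_l$ if only $s_l$ is changed. Moreover $|\xi_{l+1}|\le2d_l/G$ and $d_{l+1}\le d_l/G$.
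\end{lemma}

\begin{proof}
For $i=0$ this follows from Lemma \ref{model}(i) and $(*)$. Assume it for $i$. Move each point, by at most $\ell$, to the point given by Lemma \ref{descent}. Put $Q=\lfloor\log G/\log P\rfloor$ and $h_1=T^{1/2-\ve/4}$. The numbers
$$
\mu_s=\max_{1\le t\le P}\int\hat\Omega_{\ell_s/t}\,d\nu
$$
have sum $O(K')$. So for at least half of the $s<Q$ we have $\mu_s\le h_1$, and the inequality of Lemma \ref{descent} holds for half of the points. For such $s$, Lemma \ref{model}(ii) and the Cauchy--Schwarz inequality for the measure $\hat\Omega_{\ell_s}\nu$ give
$$
\E_{a,b}|\check\nu*\Omega_{\ell_s}(a-b)|\gg1/h_1,
$$
where $a,b$ are the points of two independent random elements of $\cA$. Choose $j$ with probability $\gamma_j/\Gamma$. By Lemma \ref{model}(iii), the quantity $|M_j*\Omega_{\ell_s/t_j}((a-b)/t_j)|$ has mean $\gg1/(h_1\Gamma)$. By (ii) it is at most $h_1+1$. So it exceeds $1/T$ with probability $\gg1/(h_1^2\Gamma)$. We can therefore fix $j$ and $b$ such that this happens for $\gg|\cA|Q/(h_1^2\Gamma)$ pairs $(a,s)$. This is more than $|\cA|T^{\ve/3}$, and these pairs form the new set $\cA$.

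Consider such a pair, and put $\ell'=\ell_s/t_j$. One of the two intervals $(a-b)/t_j\pm[T^{-10}\ell',2\ell']$ has impurity at least $4\beta$ for $M_j$. Otherwise the convolution would be $O(K'T^{-10})$, because each half of $\Omega_{\ell'}$ has integral zero. By $(*)$ this interval has a subinterval of length $\ell/(t_jG^2)$ and impurity at least $2\beta$, in which we choose the new point. Divide the old $\xi_l$ and $d_l$ by $t_j$, replace $c$ by $(c-b)/t_j$, and put $d_{i+1}=\ell/(t_jG)$.
\end{proof}

We will enlarge this tree by forming sums. Put $\zeta=(\log T)^{-2}$, $r=2\lceil\zeta^{-8}\rceil$ and $v_0=\log(40/\zeta)$. Divide $\R$ into cells of a fixed length. The \emph{information} $v$ of a real random variable $\xi$ is minus the logarithm of the probability of the cell which contains $\xi$. Write
$$
[v]_t=\min(\max(v-v_0,0),t).
$$

\begin{lemma}\label{grow}
Let $\xi^1,\dots,\xi^r$ be finitely valued and independent under a law $\mathbf Q$, with informations $v^1,\dots,v^r$. Let $\mathbf P$ be another law, and let $v$ be the information of $S=\sum(-1)^l\xi^l$ under $\mathbf P$. For $t\ge1$ we have
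$$
\E_{\mathbf P}[v]_{t+1}\ge\frac{t+1}t\,\E_{\mathbf P}\,\frac1r\sum_l[v^l]_t-\mathrm{KL}(\mathbf P\|\mathbf Q)-O(\zeta\log r),
$$
where $\mathrm{KL}$ denotes relative entropy.
\end{lemma}

\begin{proof}
We use the following case of Kesten's inequality \cite{Ke}. If each of $r'$ independent variables gives mass at most $p\le1/2$ to every interval of a given length, then their sum gives such intervals mass $O(p/\sqrt{r'})$. We claim that for $u\ge v_0$ and every interval $C$ of the length of a cell,
\begin{equation}\label{kesten}
\mathbf Q\big(S\in C,\ v^l\ge u\text{ for at least $\zeta r$ indices }l\big)\ll\zeta^{5/2}e^{-u}.
\end{equation}
Call $l$ heavy if $\mathbf Q(v^l\ge u)\ge\zeta/10$. If $\zeta r/2$ of the indices with $v^l\ge u$ are heavy, condition on the set of indices with $v^l\ge u$ and apply Kesten's inequality with $p=20e^{-u}/\zeta$. Otherwise $\zeta r/2$ of them are not heavy. Singling out one of these and applying Chernoff's bound to the others gives $2re^{-u}e^{-c\zeta r}$. This proves \eqref{kesten}, and the same bound holds with one variable omitted.

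Let $\mathcal I$ be the set of $l$ such that $v^l\ge v_0$ and at least $\zeta r$ other informations are at least $v^l$. Define $y$ by
$$
e^y=\frac\zeta{4r}\sum_le^{v^l}+\frac{\zeta^{-5/4}}r\sum_{l\in\mathcal I}e^{v^l}.
$$
Conditioning on the other variables shows that $\E_{\mathbf Q}1_{S\in C}e^{v^l}\le2$. For the second sum, condition on $\xi^l$ and use \eqref{kesten}. We obtain $\E_{\mathbf Q}1_{S\in C}e^y\le\zeta$ for every cell $C$. By the variational formula for relative entropy,
$$
\E_{\mathbf P}\max(y-v,0)\le\E_{\mathbf P}\log(1+e^{y-v})\le\mathrm{KL}(\mathbf P\|\mathbf Q)+\zeta.
$$

It remains to compare $[y]_{t+1}$ with the mean $\bar x$ of the numbers $[v^l]_t$. Let $x_1$ be the largest of these numbers, and $x_2$ the $\lfloor2\zeta r\rfloor$-th largest. Then $\bar x\le x_2+2\zeta(x_1-x_2)$. By the definition of $y$,
$$
y-v_0\ge x_1-2\log r\ \text{ if }x_1>0,\qquad y-v_0\ge x_2+3\ \text{ if }x_2>0.
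$$
If $x_1-x_2\ge6\log r$, or if $x_2>0$, it follows that $[y]_{t+1}\ge\bar x+1\ge\bar x(t+1)/t$. In the remaining case $\bar x\le12\zeta\log r$.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{th1} and \ref{th2}]
A \emph{configuration} of age $s$ consists of a function $M\in\cM$, a finite probability space with law $\sigma$ and filtration $\cF_0\subset\dots\subset\cF_D$ (with $\cF_0$ trivial), numbers $c$ and $d_i$ with $0<d_{i+1}\le d_i/G$, and $\cF_i$-measurable variables $\xi_i$ with $|\xi_{i+1}|\le2r^sd_i/G$. The \emph{window} of an outcome $\omega$ is the interval of radius $r^sd_D/G$ about $c+\sum\xi_i(\omega)$. We require that in each window $M$ differs from every constant on a set of measure at least $H_s:=X^{1/20}P^{-2s}$.

Let $v_i$ be the information of $\xi_i$ given $\cF_{i-1}$, for cells of length $d_i$. With $t=s+\log T$ put
$$
\Psi=\frac1t\sum_{i=1}^D\E[v_i]_t.
$$
Lemma \ref{tree} with $i=D$, and the uniform law on $\cA$, gives a configuration of age $0$. Here $\sum\E v_i=\log|\cA|$, and $\E\max(v_i-\log T,0)\ll1$. So $\Psi\ge\ve D/4$.

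Now take a configuration of age $s<s_*:=\lfloor\log G/(2\log P)\rfloor$. Split each window into two sets at a median of $M$, and subtract their normalized indicator functions. This gives $\phi_\omega$, supported in the window, with
$$
\int\phi_\omega=0,\qquad\|\phi_\omega\|_1=2,\qquad\|\phi_\omega\|_\infty\le2/H_s,\qquad\int M\phi_\omega\ge1.
$$
Let $\sigma'$ be \emph{any} law on our space. By Lemma \ref{model}(ii) and H\"older's inequality,
$$
T^{-O(r)}\le\int|\E_{\sigma'}\hat\phi_\omega|^r\,d\nu=\E\int\check\nu\,\psi.
$$
Here $\omega_1,\dots,\omega_r$ are independent with law $\sigma'$, and $\psi$ is the convolution of the functions $\phi_{\omega_l}((-1)^lu)$. Choose $j$ independently with law $\gamma_j/\Gamma$. By Lemma \ref{model}(iii), with probability at least $T^{-O(r)}$ we have $|\int M_j(u/t_j)\psi(u)\,du|\ge T^{-Cr}$, for a suitable constant $C$. Call $(j,\omega_1,\dots,\omega_r)$ \emph{good} in this case. Since $\int\psi=0$ and $\|\psi\|_\infty\le2^r/H_s$, the function $M_j(u/t_j)$ then differs from every constant on a subset of the support of $\psi$ of measure $H_s/P$.

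Let $\mathbf Q$ be the product of $(\gamma_j/\Gamma)$ and $r$ copies of $\sigma$. There is a law $\mathbf P$ on the good tuples such that the laws of the $\omega_l$ have average exactly $\sigma$, and $\mathrm{KL}(\mathbf P\|\mathbf Q)\ll r\log T$. Indeed, by convex duality the least possible relative entropy is
$$
\sup_\chi\Big(r\,\E_\sigma\chi-\log\E_{\mathbf Q}1_{\text{good}}\,e^{\sum_l\chi(\omega_l)}\Big).
$$
This is $O(r\log T)$ by the preceding paragraph, with $\sigma'$ proportional to $e^\chi\sigma$, and by Jensen's inequality.

For each $j$, the law $\mathbf P(\,\cdot\,|j)$ with the product filtration gives a configuration of age $s+1$. Its function is $M_j$, its variables are $t_j^{-1}\sum_l(-1)^l\xi_i(\omega_l)$, and its cell lengths are $d_i/t_j$. Apply Lemma \ref{grow} for each $i$, conditionally on $j$ and on the $(i-1)$-st product $\sigma$-algebra. By the chain rule the mean relative entropies add up to at most $\mathrm{KL}(\mathbf P\|\mathbf Q)$. So for some $j$ the new value of $\Psi$ is at least
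$$
\Psi-O\Big(\frac{D\zeta\log r+r\log T}{t+1}\Big).
$$
Over $s_*$ steps these losses add up to $o(D)$. We arrive at a configuration with
$$
\sum_i\E v_i\ge\ve Ds_*/5\gg T^{1-80\delta}.
$$

Choose a jump $J(\omega)$ of $M$ in each window. Since $r^{s_*}\le\sqrt G$, it lies within $d_i$ of $c+\xi_1+\dots+\xi_i$. Given $\cF_{i-1}$, it therefore leaves at most three possibilities for the cell of $\xi_i$. So the mutual information of $J$ and $\cF_i$, given $\cF_{i-1}$, is at least $\E v_i-\log3$. These mutual informations add up to at most the entropy of $J$, which is at most $\log V$. Hence
$$
T^{1-80\delta}\ll\log V+D=T^{1-\ve/3}+D.
$$
This is false for large $n$. So neither (P) nor (C) can occur, and both theorems are proved.
\end{proof}

\end{document}
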